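# Localization at every Diophantine frequency for multi-frequency quasi-periodic operators on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\varepsilon\Delta+V(\theta+An)$ on $\ell^2(\mathbb Z^d)$, with $V$ analytic on $\mathbb T^b$ and $d,b$ arbitrary. For an open dense set of potentials, every Diophantine frequency matrix $A$, and small $\varepsilon$, we prove Anderson localization for almost every phase. No frequencies are removed. The result covers all trigonometric polynomials that are not constant on a closed geodesic. We also prove absolute continuity of the density of states and nearly optimal logarithmic transport bounds for all phases. By duality we obtain intervals of purely absolutely continuous spectrum for weak multidimensional quasi-periodic potentials.

## 1. Introduction

Let $A$ be a real $b\times d$ matrix, and let
$$(H_\theta\psi)(n)=\varepsilon\sum_{|n'-n|_1=1}\psi(n')+V(\theta+An)\psi(n),\qquad n\in\mathbb Z^d,\quad \theta\in\mathbb T^b .$$
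We use the maximum norm on $\mathbb Z^d$ and the Euclidean norm on $\mathbb C^b$. The potential belongs to the Banach space $\mathcal A$ of $\mathbb Z^b$-periodic functions that are real on $\mathbb R^b$, continuous on $\{|\operatorname{Im}\theta|\le 2h\}$, and holomorphic inside. We call $A$ *Diophantine* if, for some $\gamma,\tau>0$,
$$\|An\|:=\operatorname{dist}(An,\mathbb Z^b)\ge\gamma|n|^{-\tau}\qquad(n\in\mathbb Z^d\setminus\{0\}).\tag{1.1}$$

The fixed-frequency localization problem asks the following. Given a Diophantine $A$ and small $\varepsilon$, does $H_\theta$ have pure point spectrum with exponentially decaying eigenfunctions for almost every $\theta$?

### Previous results

For $b=1$ the answer is yes. Cosine-type potentials were treated in [Si, FSW, J]. Eliasson [E] proved pure point spectrum for general analytic $V$ when $d=1$. Cao, Shi and Zhang [CSZ] recently proved localization for all $d$ and all nonconstant analytic $V$; see also [WYZ, LWYZ].

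For $b\ge2$, after early work of Chulaevsky and Sinai [CS], localization was proved by Bourgain and Goldstein [BG] for $d=1$, by Bourgain, Goldstein and Schlag [BGS] for $d=b=2$, by Bourgain [B] for $d=b$, and by Jitomirskaya, Liu and Shi [JLS] in general; see also [BK]. These theorems remove a set of frequencies that has no arithmetic description. In [B, JLS], even the Green's function estimate at one energy requires such a removal. To my knowledge, localization at a prescribed Diophantine frequency was not known for analytic potentials with $b\ge2$, even when $d=1$, apart from models that reduce to $b=1$.

At large coupling, absolute continuity of the density of states was proved for $b=1$ in [GS, WXYZ]. Power-logarithmic transport bounds on $\mathbb Z^d$ are due to Liu [L] and Shamis and Sodin [SS]. For general $d,b$ they rely on the frequency removal above.

### Results

A *$D$-curve* is a set
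$$\mathcal C=\{\theta\in\mathbb C^b:\ P_{ij}(\theta_i,\theta_j)=0\text{ for all }i<j\},$$
where the $P_{ij}$ are nonzero complex polynomials of degree at most $D$. For $b=1$ this means $\mathcal C=\mathbb C$. Such a set has complex dimension at most one, and the class is invariant under translations and dilations. Every algebraic curve lies in a $D$-curve for some $D$, and every line lies in a $1$-curve.

We call $V$ *$D$-admissible on* $I\subset\mathbb R$ if, for every $E\in I$ and every $D$-curve $\mathcal C$, each real point of $\mathcal C\cap\{V=E\}$ is isolated in that set. We say that $V$ has *no extra periods* if $V(\cdot+\varphi)=V$ with $\varphi\in\mathbb R^b$ implies $\varphi\in\mathbb Z^b$.

**Theorem 1.** Let $d,b\ge1$ and $0<\kappa\le1/20$. There is $D=D(d,b,\kappa)$ with the following property. Let $V\in\mathcal A$ have no extra periods and be $D$-admissible on a compact interval $I$. Then there is $\varepsilon_0=\varepsilon_0(V,I,d,\gamma,\tau,\kappa)>0$ such that, for every $A$ satisfying (1.1) and every $|\varepsilon|\le\varepsilon_0$:

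**(a)** For almost every $\theta$, the spectrum of $H_\theta$ in $I$ is pure point and simple, and the corresponding eigenfunctions decay exponentially.

**(b)** The density of states $\mathcal N(Y)=\int\langle\delta_0,1_Y(H_\theta)\delta_0\rangle\,d\theta$ is absolutely continuous on $I$.

**(c)** If $V(\mathbb T^b)$ lies in the interior of $I$, then for all $p>0$ and $t\in\mathbb R$,
$$\sup_\theta\sum_n|n|^p|\langle\delta_n,e^{-itH_\theta}\delta_0\rangle|^2\le C_p\,(\log(2+|t|))^{p/(1-2\kappa)} .$$

**Proposition 2.** Fix $D\ge1$.

**(i)** A trigonometric polynomial is $D$-admissible on $I$ if and only if it is not identically equal to any $E\in I$ on a closed geodesic $\theta+\mathbb Rq$, $q\in\mathbb Z^b\setminus\{0\}$.

**(ii)** The potentials that have no extra periods and are $D$-admissible on $\mathbb R$ form an open dense subset of $\mathcal A$.

For example, let $V=\sum_j a_j\cos2\pi\theta_j$. On a geodesic where $V$ is constant, the terms with the same nonzero $|q_j|$ must cancel. This is impossible if $|a_j|>\sum_{i>j}|a_i|$ for every $j$. So Theorem 1 covers the whole spectrum for $V=\sum_j2^{-j}\cos2\pi\theta_j$.

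For a trigonometric polynomial that is nonconstant on every closed geodesic, the condition on periods is only a normalization. Its periods form a lattice $\Gamma$ with $k\Gamma\subset\mathbb Z^b$ for some $k\ge1$. Since $\operatorname{dist}(An,\Gamma)\ge\|A(kn)\|/k$, one can pass to $\mathbb R^b/\Gamma$.

**Corollary 3.** Let $b\ge2$ and $\delta>0$. Let $k_1,\dots,k_d\in\mathbb R^b$ be the columns of a Diophantine matrix. For small $\varepsilon$ and almost every $x\in\mathbb T^d$, the operator
$$(\widetilde H_x\phi)(m)=\sum_{|m'-m|_1=1}\phi(m')+2\varepsilon\sum_{i=1}^d\cos2\pi(x_i+k_i\cdot m)\,\phi(m)$$
on $\ell^2(\mathbb Z^b)$ has purely absolutely continuous spectrum in $\{|E|\ge2b-4+\delta\}$.

On $\mathbb Z^2$ this covers all energies outside $(-\delta,\delta)$. The earlier multidimensional results [K, KPS] give the presence of absolutely continuous spectrum for most frequencies.

The exponent in (c) cannot be smaller than $p$, by [LW]. Some nondegeneracy is also necessary for (c): if $V$ is constant on $\theta+\mathbb Rq$ and $An=(\omega\cdot n)q$, then $H_\theta$ is ballistic for $\varepsilon\neq0$. We do not treat non-admissible energies, such as $E=0$ for $\cos2\pi\theta_1+\cos2\pi\theta_2$.

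### Method

Our starting point is the idea of Bradshaw, de Jong, Liu, Wang, Wang and Yang [BJL+], which builds on [JL]: a single barrier of good sites confines a wave, and a barrier can be found by counting visits of the orbit to a semi-algebraic set.

On $\mathbb Z^d$ a barrier must be a closed shell, and discrepancy bounds are too weak to produce one. We prove instead that a set containing no long algebraic arcs is visited only $N^\kappa$ times in a cube of side $N$. We then show inductively that the resonant sets contain no such arcs.

The barriers also eliminate double resonances. Behind a barrier, only $N^\kappa$ eigenvalues lie near a given energy, and the boundary has almost no effect on them. Their resultant therefore has few enough factors for Cartan's estimate to be effective.

The counting uses the determinant method of [BP, PW]; related variants appear in [HP, H]. The multiscale use of Cartan's estimate comes from [BGS, B], where resonance-free shells also occur. Resultants were used for $b=1$ in [E, GS, CSZ].

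## 2. Tools

Constants $C,c>0$ may change from line to line. We write $Q_N(x)=\{n:|n-x|\le N\}$ and $Q_N=Q_N(0)$. The symbol $B(a,R)$ denotes an open ball in $\mathbb C^b$.

The *complexity* of a semi-algebraic set is the sum of the degrees of the polynomials that define it. We use three known facts. In each, the number of variables is fixed, $B\ge2$, and the bounds do not depend on the coefficients.

**(S1)** [BPR] A set defined by a fixed first-order formula from sets of complexity at most $B$ has complexity at most $B^C$. It has at most $B^C$ connected components, and these are path connected.

**(S2)** [vdD] A set of bounded complexity and dimension at most $j$ is the union of a set of dimension less than $j$ and boundedly many graphs of $C^1$ maps over open subsets of coordinate $j$-planes. All the pieces have bounded complexity. The boundary of a semi-algebraic subset of $\mathbb R^j$ has dimension less than $j$.

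**(S3)** (Yomdin–Gromov lemma, in the form [BN, Theorem 1].) Fix $r\ge1$. A set $X\subset[-1,1]^k$ of dimension $j$ and complexity at most $B$ is covered by the images of at most $B^{C(k,r)}$ maps $(0,1)^j\to X$ whose $C^r$ norms are at most $C(k,r)$.

**Lemma 2.1 (Cartan).** Let $T,T'>0$, and let $F$ be holomorphic with $|F|\le1$.

(i) Suppose $F$ is defined on the disc $|z|<2r$ and $|F(z_*)|\ge e^{-T}$ for some $|z_*|\le r$. Then $\{|z|\le r:|F|\le e^{-T'}\}$ is covered by discs of total radius at most $Cre^{-cT'/T}$.

(ii) Suppose $F$ is defined on $B(\theta_0,10r)$, with $\theta_0$ real, and $|F(\theta_*)|\ge e^{-T}$ at a real point $\theta_*\in B(\theta_0,2r)$. Then the real points of $B(\theta_0,r)$ with $|F|\le e^{-T'}$ have measure at most $Cr^be^{-cT'/T}$.

Part (i) is classical [Le, Lecture 11]. For (ii), apply (i) with radius $3r$ on each real line through $\theta_*$, and integrate in polar coordinates.

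**Lemma 2.2 (Cartan on curves).** There is $c_0=c_0(D,b)\in(0,1)$ with the following property. Let $\mathcal C$ be a $D$-curve, and let $F_1,\dots,F_k$ be holomorphic on $B(a,R)$ with $|F_i|\le1$. Suppose that each set
$$\{\theta\in\mathcal C\cap B(a,R):|F_i(\theta)|<e^{-T}\}$$
is covered by balls of total radius at most $c_0R$. If $\min_i|F_i|\le e^{-T'}$ along a path in $\mathcal C\cap B(a,c_0R)$ from $a$ to $a'$, then
$$|a-a'|\le CkRe^{-cT'/T},$$
where $C,c$ depend only on $D,b$.

*Proof.* Normalize $a=0$ and $R=1$, and assume $a'\ne0$. The set $\Sigma=\mathcal C\cap\{|\theta|=1/2\}$ has real dimension at most one, because $|\theta|^2$ is strictly subharmonic on smooth complex curves. By (S3), for small $\rho$ it is covered by $C/\rho$ balls of radius $\rho$ centred on $\Sigma$.

For a random unit vector $\xi\in\mathbb C^b$ and a fixed $\theta\neq0$, the probability that $|\xi\cdot\theta|<4\rho|\theta|$ is $O(\rho^2)$. Hence, for a small $\rho=\rho(D,b)$, some $\xi$ satisfies
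$$|\xi\cdot\theta|\ge\rho\ \text{ on }\Sigma,\qquad |\xi\cdot a'|\ge\rho|a'|.$$

Discard the isolated points of $\mathcal C$, which the path cannot meet. The map $\theta\mapsto\xi\cdot\theta$ from $\{\theta\in\mathcal C:|\theta|<1/2,\ |\xi\cdot\theta|<\rho\}$ to the disc $|z|<\rho$ is proper. It is therefore a finite branched covering. By (S1) it has at most $C$ sheets.

Let $\Phi_i(z)$ be the product of $F_i$ over the fibre of $z$, with multiplicities. Then $\Phi_i$ is holomorphic, $|\Phi_i|\le1$, and $|\Phi_i(\xi\cdot\theta)|\le|F_i(\theta)|$.

Put $c_0=\rho/4$. The projections of the exceptional balls do not cover $|z|\le\rho/2$, so $|\Phi_i|\ge e^{-CT}$ somewhere in that disc. By Lemma 2.1(i), the projected path is covered by discs of total radius at most $Cke^{-cT'/T}$. It is connected and has diameter at least $\rho|a'|$, which gives the bound. ∎

The class of $D$-curves is compact in the following sense. Given a sequence $\mathcal C_k$, normalize the defining polynomials and pass to a subsequence along which they converge. The limiting polynomials define a $D$-curve that contains every limit of points $\theta_k\in\mathcal C_k$.

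**Lemma 2.3.** Let $V$ be $D$-admissible on a compact interval $I$. There is $h_0\in(0,h)$ with the following property. If $\|\widetilde V-V\|_{\mathcal A}\le h_0$, $E\in I$, and $\mathcal C$ is a $D$-curve, then every point of $\mathcal C\cap\{\widetilde V=E\}$ with $|\operatorname{Im}\theta|\le h_0$ is isolated in that set.

*Proof.* Otherwise, after integer translations, there are $V_k\to V$, $E_k\to E\in I$, $\mathcal C_k\to\mathcal C$ and $a_k\to a\in\mathbb R^b$, with $a_k$ non-isolated in $\mathcal C_k\cap\{V_k=E_k\}$.

In $B(a,h)$, this analytic set has a positive-dimensional irreducible component through $a_k$. That component is connected and noncompact, so it meets every sphere $|\theta-a|=\rho$ with $|a_k-a|<\rho<h$. In the limit, $\mathcal C\cap\{V=E\}$ contains $a$ and meets every small sphere around $a$. This contradicts admissibility. ∎

## 3. Counting visits of the orbit

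**Theorem 3.1.** Given $d,b$ and $\sigma>0$, there are $D$ and $C_1$ such that the following holds for $N\ge N_0(d,b,\sigma,\gamma,\tau)$. Let $S\subset[0,1]^b$ be semi-algebraic of complexity at most $B$, with $B\ge2$. Suppose that every path in $S$ that lies in a $D$-curve has diameter at most $\eta=e^{-(\log N)^2}$. Then, for every $A$ satisfying (1.1) and every $\theta\in\mathbb R^b$,
$$\#\{n\in Q_N:\theta+An\in S+\mathbb Z^b\}\le B^{C_1}N^\sigma .$$

*Proof.* We may assume that the entries of $\theta$ and $A$ lie in $[0,1]$. Put
$$k=d+b,\qquad q=(d+2)N,\qquad \beta=\sigma/(2k^2),\qquad \delta=q^{-\beta}.$$
For each $n$ being counted, choose $m\in\mathbb Z^b$ with $\theta+An-m\in S$. Let $\mathcal P\subset[-1,1]^k$ be the set of points $(n,m)/q$. The affine map
$$\pi(x,y)=\theta+q(Ax-y)$$
sends distinct points of $\mathcal P$ to points of $S$ at distance at least $\gamma(2N)^{-\tau}$.

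**Step 1.** *Let $X\subset[-1,1]^j$, with $1\le j\le k$, have dimension less than $j$ and complexity at most $B'$, where $B'\ge2$. Then the points of $q^{-1}\mathbb Z^j\cap[-1,1]^j$ within $2\sqrt\eta$ of $X$ lie on at most $B'^C\delta^{-k}$ algebraic hypersurfaces, of degree bounded in terms of $k,\sigma$.*

Choose $d_0$ so large that $r=\lceil4d_0/\beta\rceil$ and $m_0=\binom{d_0+j}{j}$ satisfy $r^{j-1}\le m_0/2$. Parametrize $X$ by (S3) with smoothness $r$. Cut the domain of each chart $\chi$ into $O(\delta^{-k})$ cubes of side at most $\delta$.

Take $m_0$ rational points near the image of one cube. For large $N$ they have the form $x_i=\chi(u_i)+O(\delta^r)$. Consider the $m_0\times m_0$ matrix of monomials $(x_i^\alpha)$ of total degree at most $d_0$. Its entries are bounded by $1$.

By Taylor's formula, $x_i^\alpha$ is a polynomial of degree less than $r$ in $u_i$, up to $O(\delta^r)$. These polynomials lie in a space of dimension at most $r^{j-1}\le m_0/2$. So at least $m_0/2$ singular values of the matrix are $O(\delta^r)$, and its determinant is
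$$O(\delta^{rm_0/2})=O(q^{-2d_0m_0}).$$
The determinant also belongs to $q^{-d_0m_0}\mathbb Z$, so it vanishes for large $N$.

Thus the monomial vectors of all these rational points span a proper subspace. The points therefore lie on one hypersurface of degree at most $d_0$.

**Step 2.** *For every $j\le k$ and $B_0$ there are $D,C$ such that, under the hypothesis on $S$,*
$$\#(\mathcal P\cap Y)\le B^C\delta^{-kj}$$
*for every semi-algebraic $Y\subset[-1,1]^k$ of dimension at most $j$ and complexity at most $B_0$.*

We use induction on $j$. The case $j=0$ follows from (S1). For $j\ge1$, by (S2) and induction we may assume that $Y$ is the graph of a $C^1$ map over an open set $U\subset\mathbb R^j$. Let $f:U\to\mathbb R^b$ be $\pi$ expressed in these coordinates. Its graph has bounded complexity. Cover $U$ by the sets
$$U_0=\{|\partial_if_l|\le\sqrt\eta\text{ for all }i,l\},\qquad U_{il}=\{|\partial_if_l|>\sqrt\eta\}.$$

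By (S3) with $r=1$, the set $f(U_0)$ is covered by boundedly many sets of diameter $O(\sqrt\eta)$. Since $\pi(\mathcal P)$ is $\gamma(2N)^{-\tau}$-separated, only boundedly many points of $\mathcal P\cap Y$ lie over $U_0$.

Next let $W=U_{il}\cap f^{-1}(S)$, and take a segment in $W$ parallel to the $i$-th axis. Its image under $f$ has dimension at most one and bounded complexity. Each projection of that image to a coordinate plane therefore lies in the zero set of a nonzero polynomial of bounded degree. So the image lies in a $D$-curve, provided $D$ is large in terms of $B_0$ and $k$.

By hypothesis the image has diameter at most $\eta$. Since $|\partial_if_l|>\sqrt\eta$ along the segment, the segment has length at most $\sqrt\eta$. Hence every point of $W$ is within $2\sqrt\eta$ of $\partial W$.

The set $\partial W$ has dimension less than $j$ and complexity at most $B^C$. By Step 1, the points of $\mathcal P\cap Y$ over $W$ lie over $B^C\delta^{-k}$ hypersurfaces of bounded degree. The part of $Y$ over each hypersurface has dimension less than $j$, and its complexity is bounded independently of $B$ and $N$. The induction hypothesis completes Step 2.

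Taking $Y=[-1,1]^k$ gives $\#\mathcal P\le B^Cq^{\sigma/2}$, which proves the theorem. ∎

## 4. Estimates at one energy

From now on $D$ is given by Theorem 3.1 with $\sigma=\kappa/2$, and $V$ satisfies the hypotheses of Theorem 1. Let $I_N$ be the closed $1/N$-neighbourhood of $I$. Put
$$\ell(N)=\lfloor N^\nu\rfloor,$$
where $\nu=\nu(d,b,\kappa)\le10^{-4}$ is fixed in Lemma 4.2.

We shall prove two statements, $(W_N)$ in this section and $(R_N)$ in the next. For each we show that, when $N$ is large,

- it holds if $|\varepsilon|\le e^{-5N}$ (the initial step);
- it follows from the statements at scales in $[\ell(\ell(N)),N)$ (the inductive step).

The meaning of "large" is uniform in $|\varepsilon|\le1$ and in $A$ satisfying (1.1). Choose $N_0$ above all these thresholds. Then choose $N_1$ with $\ell(\ell(N_1))\ge N_0$, and take $\varepsilon_0\le e^{-5N_1}$. Both statements will then hold for all $N\ge N_0$.

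### Regular sites

A *box* is a product of integer intervals. Let $H_\Lambda(\theta)$ be the restriction of $H_\theta$ to $\Lambda$, and let $G_\Lambda=(H_\Lambda(\theta)-E)^{-1}$. Complex $\theta$ and $E$ are allowed.

Call $(\theta,E)$ *$(N,k)$-good* if, for every box with $0\in\Lambda\subset Q_N$, the inverse $G_\Lambda$ exists and
$$|G_\Lambda(x,y)|\le ke^N\ \text{ for all }x,y,\qquad |G_\Lambda(0,y)|\le ke^{-N-N^{2/3}}\ \text{ for }|y|=N .$$
The resolvent identity gives the following *stability* property for $k\le3$ and large $N$: changing the diagonal entries by $O(e^{-5N})$ turns $(N,k)$-good into $(N,k+1)$-good.

A site $x$ is *$N$-regular* for $(\theta,E)$ if $(\theta+Ax,E)$ is $(N,3)$-good. Otherwise it is *$N$-singular*.

> **$(W_N)$** Let $E\in I_N$. If a path lies in a $D$-curve and in $\{|\operatorname{Im}\theta|\le1/N\}$, and $(\theta,E)$ is $(N,1)$-good at none of its points, then its diameter is at most $e^{-N^{1/4}}$.

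**Lemma 4.1.** Let $\ell$ be large and $\mu=1+\frac12\ell^{-1/3}$. Let $\Lambda$ be a box or $\mathbb Z^d$, and let $U\subset\Lambda$ consist of $\ell$-regular sites for $(\theta_0,E_0)$. Suppose $|\theta-\theta_0|,|E-E_0|\le e^{-5\ell}$. If $\psi:\Lambda\to\mathbb C$ is bounded on $U$ and $f=(H_\Lambda(\theta)-E)\psi$, then for $x\in U$,
$$|\psi(x)|\le\sup_{\substack{y\in\Lambda\setminus U\\ \operatorname{dist}(y,U)\le\ell+1}}e^{-\mu|x-y|}|\psi(y)|+2e^{2\ell}\sup_{\operatorname{dist}(y,U)\le\ell}|f(y)|.\tag{4.1}$$
Moreover, if $\#\Lambda\le e^\ell$, the number of singular values of $H_\Lambda(\theta)-E$ below $e^{-3\ell}$ is at most the number of $\ell$-singular sites for $(\theta_0,E_0)$ in $\Lambda$.

*Proof.* By stability and the resolvent identity on the box $\Lambda\cap Q_\ell(x)$,
$$|\psi(x)|\le e^{-\mu(\ell+1)}\max_{|y-x|=\ell+1}|\psi(y)|+e^{2\ell}\max_{|y-x|\le\ell}|f(y)|.$$
Iterate at a maximizing site until it leaves $U$. If it never leaves, the first term tends to zero. This proves (4.1).

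Now let $U$ be the set of all regular sites of $\Lambda$. For $\psi$ supported in $U$, (4.1) gives $\|\psi\|\le e^{3\ell}\|f\|$. The last assertion follows by min–max. ∎

**Lemma 4.2.** Assume $(W_\ell)$, with $\ell$ large, and let $E\in I_\ell$.

(i) Fix a $D$-curve and a ball contained in $\{|\operatorname{Im}\theta|\le1/\ell\}$. The points of their intersection that are not $(\ell,3)$-good are covered by $\ell^C$ closed balls of radius $e^{-\ell^{1/4}}$.

(ii) If $\ell=\ell(N)$ and $|\operatorname{Im}\theta|\le1/\ell$, then $Q_{13N}$ contains at most $N^\kappa$ sites that are $\ell$-singular for $(\theta,E)$.

*Proof.* Work on the domain where $\operatorname{Re}\theta\in[-1,2]^b$ and $|\operatorname{Im}\theta|\le1/\ell$. Truncating the Fourier series and then the Taylor series, approximate each $V(\theta+An)$ within $e^{-5\ell}$ by a polynomial of degree at most $\ell^2$.

Let $S$ be the set where the resulting matrices are not $(\ell,2)$-good. By Cramer's rule, $S\subset\mathbb R^{2b}$ is semi-algebraic of complexity at most $\ell^{C_2}$, where $C_2=C_2(d,b)$. By stability, $S$ contains every point that is not $(\ell,3)$-good, and it contains no $(\ell,1)$-good point.

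The intersection of $S$ with a $D$-curve has at most $\ell^C$ path components. Each has diameter at most $e^{-\ell^{1/4}}$ by $(W_\ell)$. Together with periodicity, this proves (i).

For (ii), apply Theorem 3.1 at scale $13N$ to $\{x\in[0,1]^b:x+i\operatorname{Im}\theta\in S\}$. Its hypothesis follows from $(W_\ell)$, because complex translates of $D$-curves are $D$-curves. The count is at most $\ell^{C_1C_2}(13N)^{\kappa/2}$. Fix $\nu$ so that $C_1C_2\nu\le\kappa/4$. ∎

**Barriers.** Put $w=N^{1-\kappa}/20$, and let $M_0\in[N/2,11N]$. For any one or two pairs $(\theta,E)$ as in (ii), there is an integer $M\in[M_0,M_0+N/3]$ such that
$$\text{every }x\text{ with }\bigl||x|-M\bigr|\le w\text{ is }\ell(N)\text{-regular for these pairs.}\tag{4.2}$$
Indeed, the singular sites exclude at most $2N^\kappa(2w+1)<N/3-1$ values of $M$.

**Lemma 4.3.** Let $N$ be large, assume $(W_{\ell(N)})$, and let $|\operatorname{Im}\theta|\le1/N$ and $E\in I_N$. Let $\Lambda\ni0$ be a box or $\mathbb Z^d$. Suppose that
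$$\|u\|\le e^{\sqrt N}\|(H_\Lambda(\theta)-E)u\|\quad\text{for all }u\text{ supported in }\Lambda\cap Q_N.\tag{4.3}$$
If $(H_\Lambda(\theta)-E)\psi=0$ on $\Lambda\cap Q_{N-1}$, then
$$|\psi(0)|\le e^{-N-N^{2/3}-\sqrt N}\max_{\Lambda\cap Q_N}|\psi|.$$

*Proof.* Write $\ell=\ell(N)$ and $m(r)=\max_{\Lambda\cap Q_r}|\psi|$. List in increasing order $0$, $N$, and the norms of the $\ell$-singular sites in $Q_N$. We claim that consecutive entries $a<a'$ satisfy
$$m(a)\le e^{20\sqrt N-\mu(a'-a)}m(a').\tag{4.4}$$
This is trivial if $a'-a\le10\sqrt N$.

Otherwise put $r=a+\lceil3\sqrt N\rceil$, and apply (4.1) with $U=\{x\in\Lambda:a<|x|<a'-\ell\}$. For $|x|\in\{r,r+1\}$ it gives
$$|\psi(x)|\le e^{-3\sqrt N}m(a)+e^{-\mu(a'-a-4\sqrt N)}m(a').$$
The vector $(H_\Lambda-E)1_{Q_r}\psi$ involves only these values of $\psi$. So (4.3) bounds $m(a)$ by $e^{2\sqrt N}$ times the right side. Absorbing the first term proves (4.4).

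There are at most $N^\kappa+1$ consecutive pairs. Multiplying (4.4) gives $|\psi(0)|\le\exp(40N^{0.55}-\mu N)\,m(N)$. This suffices, because $(\mu-1)N\ge\frac12N^{1-\nu/3}$. ∎

### Proof of $(W_N)$

If $(W_N)$ fails, there is a path as in its statement from some $a$ to some $a'$, contained in the closed ball about $a$ of radius
$$|a-a'|=\tfrac12e^{-N^{1/4}}.\tag{4.5}$$
In both steps we contradict (4.5) using Lemma 2.2.

**Initial step.** Put $R=h_0/2$. There is a constant $T$ such that, for all $N\ge T$, $E\in I_N$, $|\operatorname{Im}a|\le1/N$ and $D$-curves $\mathcal C$, the set
$$\{\theta\in\mathcal C\cap B(a,R):|V(\theta)-E|<e^{-T}\}$$
is covered by balls of total radius at most $c_0R$.

To see this, take counterexamples with $T\to\infty$ and pass to a limit, using periodicity. The limiting set $\mathcal C\cap\{V=E\}\cap\overline{B(a,R)}$ is finite by Lemma 2.3. Small open balls around its points eventually cover the counterexamples, which is a contradiction.

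If $|\varepsilon|\le e^{-5N}$ and $|V(\theta+An)-E|>2e^{-N}$ for all $n\in Q_N$, a Neumann series shows that $(\theta,E)$ is $(N,1)$-good. We can therefore apply Lemma 2.2 to the functions $(V(\cdot+An)-E)/C$, $n\in Q_N$. It gives $|a-a'|\le CN^de^{-cN}$, contrary to (4.5).

**Inductive step.** Put $\ell=\ell(N)$, $K=\ell^5$ and $R=e^{-5\ell}$. Fix a box with $0\in\Lambda\subset Q_N$. Let $s_1(\theta)\le s_2(\theta)\le\cdots$ be the singular values of $H_\Lambda(\theta)-E$. Let $k$ be the number of $s_j(a)$ below $e^{-3\ell}$. By Lemmas 4.1 and 4.2, $k\le N^\kappa$.

Define the holomorphic function
$$F_\Lambda(\theta)=\frac{\det(H_\Lambda(\theta)-E)}{2\prod_{j>k}s_j(a)}.$$
On $B(a,R)$ we have $|s_j(\theta)-s_j(a)|\le CR$. Thus $s_j(\theta)/s_j(a)=1+O(e^{-2\ell})$ for $j>k$, and
$$\tfrac14\prod_{j\le k}s_j(\theta)\le|F_\Lambda(\theta)|\le\prod_{j\le k}s_j(\theta)\le1.$$

If all sites of $Q_N$ are $K$-regular for $(\theta,E)$, then $s_1(\theta)\ge e^{-3K}$, so $|F_\Lambda(\theta)|\ge e^{-N^{1/10}}$. By Lemma 4.2(i) at scale $K$, the remaining points of $\mathcal C\cap B(a,R)$ are covered by balls of total radius
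$$CN^dK^Ce^{-K^{1/4}}\le c_0R.$$

At every point of the path, some box has $s_1<e^{-\sqrt N}$. Otherwise Lemma 4.3, applied to $G_\Lambda\delta_y$ with $|y|=N$, would show that the point is $(N,1)$-good. For such a box, $k\ge1$ and $|F_\Lambda|\le e^{-\sqrt N}$.

There are $O(N^{2d})$ boxes. Lemma 2.2 gives $|a-a'|\le CN^{2d}e^{-cN^{2/5}}$, contrary to (4.5). ∎

## 5. Eliminating double resonances

For real $\theta$, an *$(E,\delta)$-mode of $\theta$ in $\Lambda$* is a unit vector $u$ supported in $\Lambda$ with $\|(H_\theta-E)u\|\le\delta$. The operator here acts on all of $\mathbb Z^d$. Put $\eta_N=e^{-\sqrt N}$, and define two closed subsets of $\mathbb T^b$.

- $Z_N(\varphi)$ is the set of $\theta$ such that, for some $E\in I_N$, both $\theta$ and $\theta+\varphi$ have an $(E,\eta_N)$-mode in $Q_N$.
- $Z_N^\perp$ is the set of $\theta$ that have two orthogonal $(E,\eta_N)$-modes in $Q_N$ for some $E\in I_N$.

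Call $\varphi\in\mathbb R^b$ *$N$-separated* if $\|\varphi+An\|\ge e^{-N^{1/20}}$ for all $|n|\le10N$.

> **$(R_N)$** The set $Z_N^\perp$, and the set $Z_N(\varphi)$ for each $N$-separated $\varphi$, have measure at most $e^{-N^{1/4}}$.

### Initial step

The functions $(V(\cdot+\varphi)-V)/\|\varphi\|$, for $\varphi\notin\mathbb Z^b$, are uniformly bounded on $\{|\operatorname{Im}\theta|\le h\}$. Every limit of them is either a member of the family or a derivative of $V$ in a real unit direction. No limit vanishes identically, because $V$ has no extra periods.

By Montel's theorem, their suprema on real balls of radius $h/10$ are uniformly bounded below. Lemma 2.1(ii) therefore gives
$$\operatorname{mes}\{\theta:|V(\theta+\varphi)-V(\theta)|\le\delta\}\le C(\delta/\|\varphi\|)^c.\tag{5.1}$$

Let $|\varepsilon|\le e^{-5N}$. If $\theta\in Z_N(\varphi)$, then
$$|V(\theta+An)-V(\theta+\varphi+An')|\le6\eta_N$$
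for some $n,n'\in Q_N$. If $\theta\in Z_N^\perp$, the same holds with $\varphi=0$ and $n\ne n'$. In both cases $\|\varphi+A(n'-n)\|\ge e^{-N^{1/20}}$. So (5.1) and a union bound prove $(R_N)$.

### Good phases from smaller scales

We now assume the statements at the smaller scales. Put
$$\ell=\ell(N),\qquad K=\ell^5,\qquad J=\ell^{25},\qquad L=\ell^{600}.$$
Then $L\le N^{0.06}$, and $N$ is bounded by a fixed power of $\ell$.

**Lemma 5.1.** Let $P\in\{K,L\}$ and $E\in I_{N/2}$. Let $u$ be an $(E,2e^{-P})$-mode of $\theta$ in $Q_{12N}$. There is a nonempty set $X\subset\operatorname{supp}u$ such that:

- for each $x\in X$, the phase $\theta+Ax$ has an $(E,\eta_P)$-mode in $Q_P$;
- the norm of $u$ outside $\bigcup_{x\in X}Q_P(x)$ is at most $e^{-P^{3/5}}$.

*Proof.* Let $w_1=\lceil P^{4/5}\rceil$. Let $\Omega$ be the $w_1$-neighbourhood of the $\ell(P)$-singular sites for $(\theta,E)$, and let $\Omega_j$ be its nearest-neighbour components.

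Each $\Omega_j$ has diameter at most $P$. Otherwise a path in $\Omega_j$ starting at some $x$ would attain every distance $0,\dots,P$ from $x$. One singular site accounts for at most $2w_1+1$ of these distances. Lemma 4.2(ii) at the phase $\theta+Ax$ would then give $P\le P^\kappa(2w_1+1)$, which is false.

By (4.1), $|u|\le2e^{-w_1}$ at all sites outside $\Omega$ and at their neighbours. Hence
$$\|1_{\Omega^c}u\|\le e^{-P^{3/4}},\qquad\|(H_\theta-E)1_{\Omega_j}u\|\le e^{-P^{3/4}}.$$
Keep the components with $\|1_{\Omega_j}u\|\ge e^{-P^{2/3}}$, and choose one point of $\operatorname{supp}u$ in each. Normalizing and translating $1_{\Omega_j}u$ gives the required modes. The part of $u$ outside these components has norm at most $e^{-P^{3/4}}+CN^de^{-P^{2/3}}\le e^{-P^{3/5}}$. ∎

**Lemma 5.2.**

(i) There is a set $\mathcal E_N$ of measure at most $e^{-K^{1/4}/2}$ such that no $\theta\notin\mathcal E_N$ has two orthogonal $(E,2e^{-K})$-modes in $Q_{12N}$ with $E\in I_{N/2}$.

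(ii) Suppose $\|\varphi+An\|\ge e^{-L^{1/20}}$ for all $|n|\le10N$. Outside a set of $\theta$ of measure at most $e^{-L^{1/4}/2}$, there is no $E\in I_{N/2}$ for which both $\theta$ and $\theta+\varphi$ have $(E,2e^{-L})$-modes in $Q_{2N}$.

*Proof.* (i) Suppose $\theta$ has two such modes. Apply Lemma 5.1 to both, and take the union of the two sets $X$.

If this union contains $x,y$ with $|x-y|>10K$, then $\theta+Ax\in Z_K(A(y-x))$. The shift $A(y-x)$ is $K$-separated by (1.1).

Otherwise, for any $x$ in the union, both modes have norm at most $e^{-K^{3/5}}$ outside $Q_{11K}(x)$. Truncating and orthonormalizing them shows that $\theta+Ax\in Z^\perp_{11K}$.

Now use $(R_K)$, $(R_{11K})$, and a union bound over $x,y\in Q_{12N}$.

(ii) If both modes exist, Lemma 5.1 gives $x,y\in Q_{2N}$ with $\theta+Ax\in Z_L(\varphi+A(y-x))$. This shift is $L$-separated, since $4N+10L\le10N$. Use $(R_L)$ and a union bound. ∎

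### Eigenvalues behind a barrier

Fix real $\theta_0$ and $\varphi$, an energy $E_0\in I_N$, and $M_0\in\{N,11N\}$. Choose $M$ by (4.2) for the pairs $(\theta_0,E_0)$ and $(\theta_0+\varphi,E_0)$. Put $\Lambda=Q_M$ and $r=e^{-7\ell}$.

By the pigeonhole principle, there is $\rho\in[e^{-6\ell},2e^{-6\ell}]$ such that the circle $|E-E_0|=\rho$ has distance at least $e^{-6\ell}N^{-d-1}$ from the spectra of $H_\Lambda(\theta_0)$ and $H_\Lambda(\theta_0+\varphi)$. We call the disc inside this circle the *window*.

These two matrices are self-adjoint, and $r$ is much smaller than that distance. So, for complex $\theta\in B(\theta_0,10r)$, no eigenvalue of $H_\Lambda(\theta)$ or $H_\Lambda(\theta+\varphi)$ lies on the circle. Denote their eigenvalues in the window by $E_i(\theta)$ and $E_j'(\theta)$, respectively. They have three properties.

**(B1)** Each family has at most $N^\kappa$ members, by Lemmas 4.1 and 4.2 at $\theta_0$ and $\theta_0+\varphi$. The symmetric polynomials of each family are holomorphic in $\theta$, by contour integration of the resolvent.

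**(B2)** For real $\theta$, a unit eigenvector with eigenvalue $E$ in the window is an $(E,\eta_N)$-mode of the corresponding phase, and $E\in I_{N/2}$. Indeed, (4.1) and (4.2) bound the eigenvector by $e^{-w}$ on $|x|=M$.

**(B3)** For real $\theta\notin\mathcal E_N$, we have $|E_i(\theta)-E_j(\theta)|>e^{-K}$ when $i\ne j$. This follows from (B2) and Lemma 5.2(i).

The next lemma is needed for very small shifts.

**Lemma 5.3.** Let $\theta_1\in B(\theta_0,r)$ be real, with $\theta_1\notin\mathcal E_N$. Let $v$ be a real unit vector, and put $r_1=e^{-2K}$. For $|z|<4r_1$, the window eigenvalues of $H_\Lambda(\theta_1+zv)$ are simple and are given by holomorphic functions $\lambda_j(z)$. Each is at distance at least $e^{-K}/2$ from the other eigenvalues. On $|z|\le2r_1$ we have $|\lambda_j'|\le C$ and $|\lambda_j''|\le C/r_1$. Finally,
$$\min_j|\lambda_j'(z)|\ge e^{-\ell^{26}}\tag{5.2}$$
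for all $z\in[-r_1,r_1]$ outside a set of measure at most $r_1/2$.

*Proof.* At $z=0$ the matrix is self-adjoint. By (B3) and the choice of the circle, each window eigenvalue is at distance at least $e^{-K}$ from all the other eigenvalues. The perturbation has norm $O(r_1)$. This gives holomorphic simple branches with $|\lambda_j(z)-\lambda_j(0)|\le Cr_1$. Cauchy's estimates give the upper bounds on the derivatives.

Fix $j$. Apply Lemma 4.2(i) at scale $J$ and energy $\lambda_j(0)$ to the lines $\theta_1+An+\mathbb Cv$, for $n\in\Lambda$. Since $CN^dJ^Ce^{-J^{1/4}}<r_1$, there is $z\in[-r_1,r_1]$ at which all sites of $\Lambda$ are $J$-regular for this energy. By Lemma 4.1, $|\lambda_j(z)-\lambda_j(0)|\ge e^{-3J}$.

Hence $|\lambda_j'|\ge e^{-3J}$ somewhere on $[-r_1,r_1]$. By Lemma 2.1(i), the subset of this interval where $|\lambda_j'|<e^{-\ell^{26}}$ has measure at most $Cr_1e^{-c\ell}$. Sum over the at most $N^\kappa$ indices $j$. ∎

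### The inductive step for $(R_N)$

There are three cases.

- **Case 0.** We estimate $Z_N^\perp$. Take $\varphi=0$ and $M_0=N$.
- **Case 1.** We estimate $Z_N(\varphi)$, and $\varphi$ satisfies the hypothesis of Lemma 5.2(ii). Take $M_0=N$.
- **Case 2.** We estimate $Z_N(\varphi)$ for any other $N$-separated $\varphi$. Then $\varphi+An_0\equiv s \pmod{\mathbb Z^b}$ for some $|n_0|\le10N$, where
$$e^{-N^{1/20}}\le|s|<e^{-\ell^{30}}.$$
A mode of $\theta+\varphi$ in $Q_N$ translates to a mode of $\theta+s$ in $Q_{11N}$. Replace $\varphi$ by $s$ in the barrier construction, and take $M_0=11N$.

Cover $\mathbb T^b$ by $Cr^{-b}$ real balls of radius $r$. Cover $I_N$ by $Ce^{6\ell}$ intervals of radius $e^{-6\ell}/2$ centred in $I_N$. For each pair of centres $(\theta_0,E_0)$, make the barrier construction and put
$$F=\prod_{i\ne j}(E_i-E_j)\ \text{ in Case 0},\qquad F=\prod_{i,j}(E_i-E_j')\ \text{ in Cases 1 and 2}.$$
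By (B1), $F$ is holomorphic on $B(\theta_0,10r)$. It has at most $N^{1/10}$ factors, each of modulus at most $1$.

Suppose that a real $\theta\in B(\theta_0,r)$ belongs to the set being estimated, with an energy $E$ in the interval about $E_0$. The modes are supported in $\Lambda$. By the spectral theorem, $H_\Lambda(\theta)$ has two eigenvalues within $2\eta_N$ of $E$ in Case 0. In the other cases, each of the two matrices has one. These eigenvalues lie in the window, so
$$|F(\theta)|\le4e^{-\sqrt N}.\tag{5.3}$$

We next find a real $\theta_*\in B(\theta_0,2r)$ at which every factor has modulus at least $e^{-N^{1/10}}$. The exceptional sets in Lemma 5.2 have measure $o(r^b)$, so neither covers a real ball of radius $r$.

In Case 0, take any real $\theta_*\in B(\theta_0,r)$ outside $\mathcal E_N$ and use (B3).

In Case 1, take it outside the set of Lemma 5.2(ii). By (B2), every factor has modulus greater than $e^{-L}$.

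In Case 2, take a real $\theta_1\in B(\theta_0,r)$ outside $\mathcal E_N$, and apply Lemma 5.3 with $v=s/|s|$. Choose $z$ satisfying (5.2), and put $\theta_*=\theta_1+zv$. The factors are $\lambda_i(z)-\lambda_j(z+|s|)$. For $i\ne j$ their moduli are at least $e^{-K}/3$. For $i=j$, Taylor's formula gives the lower bound
$$|s|e^{-\ell^{26}}-C|s|^2e^{2K}\ge\tfrac12|s|e^{-\ell^{26}}\ge e^{-N^{1/10}}.$$

Thus $|F(\theta_*)|\ge e^{-N^{1/5}}$ in all cases. By Lemma 2.1(ii), the real points of $B(\theta_0,r)$ satisfying (5.3) have measure at most $Cr^be^{-cN^{3/10}}$. Summing over the centres gives
$$Ce^{6\ell}e^{-cN^{3/10}}\le e^{-N^{1/4}}.$$
This proves $(R_N)$. ∎

## 6. Proof of Theorem 1

The statements $(W_N)$ and $(R_N)$ now hold for all large $N$.

**(a)** By (1.1), $An$ is $N$-separated when $N$ is large and $10N<|n|\le12N$. By Borel–Cantelli, almost every $\theta$ satisfies
$$\theta\notin Z_N^\perp\cup\bigcup_{10N<|n|\le12N}Z_N(An)\qquad\text{for all large }N.\tag{6.1}$$
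Fix such a $\theta$. Let $\psi\ne0$ be a polynomially bounded solution of $H_\theta\psi=E\psi$, with $E\in I$.

Choose a barrier (4.2) with $M_0=N/2$. By (4.1), $|\psi(x)|\le CN^Ce^{-w}$ for $|x|\in\{M,M+1\}$. For large $N$, the norm of $1_{Q_M}\psi$ is bounded below. Its normalization is therefore an $(E,\eta_N)$-mode of $\theta$ in $Q_N$.

Given a large $|n|$, take $N=\lfloor|n|/11\rfloor$. By (6.1), $\theta+An$ has no $(E,\eta_N)$-mode in $Q_N$. So (4.3) holds at that phase with $\Lambda=\mathbb Z^d$. Lemma 4.3 gives
$$|\psi(n)|\le e^{-N}\max_{Q_N(n)}|\psi|\le e^{-|n|/12}\qquad\text{for large }|n|.\tag{6.2}$$

By Schnol's theorem, spectrally almost every energy has a nonzero polynomially bounded solution. Hence the spectrum in $I$ is pure point, with eigenfunctions satisfying (6.2).

If an eigenvalue in $I$ had two orthogonal eigenfunctions, truncating and orthonormalizing them would give $\theta\in Z_N^\perp$ for all large $N$. So the eigenvalues are simple.

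**(b)** Suppose that a Borel set $Y\subset I$ has Lebesgue measure zero and $\mathcal N(Y)>0$. By (a), $H_\theta$ has an eigenvalue in $Y$ for a set of $\theta$ of positive measure.

By measurable selection and Lusin's theorem, there is a compact set $\Theta$ of positive measure carrying continuous eigenpairs $(E(\theta),u_\theta)$. Here $E(\theta)\in Y$, and $u_\theta$ is a real unit vector in $\ell^2$. Shrinking $\Theta$, we may assume that $|u_\theta(n)|\le Ce^{-|n|/12}$ and $\langle u_\theta,u_{\theta'}\rangle\ge1/2$ on $\Theta$. The identity
$$(E(\theta')-E(\theta))\langle u_\theta,u_{\theta'}\rangle=\langle u_\theta,(H_{\theta'}-H_\theta)u_{\theta'}\rangle\tag{6.3}$$
shows that $E$ is Lipschitz on $\Theta$.

Let $v$ be the first coordinate vector, and put $g(\theta)=\sum_n\partial_vV(\theta+An)u_\theta(n)^2$. Near a point where $g\neq0$, (6.3) shows that $E$ is bi-Lipschitz on the sections of $\Theta$ parallel to $v$. These sections are null, because $Y$ is null. By Fubini, $g=0$ almost everywhere on $\Theta$.

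The measures of the sets $\mathcal E_N$ are summable. We can therefore choose $\theta_0\in\Theta$ that lies outside $\mathcal E_N$ for all large $N$ and is a density point of $\{g=0\}$ along $\theta_0+\mathbb Rv$. Make the barrier construction with $E_0=E(\theta_0)$, $\varphi=0$ and $M_0=N$. Apply Lemma 5.3 with $\theta_1=\theta_0$.

For large $N$, some $z\in[-r_1,r_1]$ satisfies (5.2) and also $\theta=\theta_0+zv\in\Theta$ with $g(\theta)=0$. At this point,
$$\|(H_\Lambda(\theta)-E(\theta))1_\Lambda u_\theta\|\le e^{-N/13},\qquad|E(\theta)-E_0|\le Cr_1.$$
So $E(\theta)$ is within $2e^{-N/13}$ of some $\lambda_j(z)$. That eigenvalue has a gap of at least $e^{-K}/2$, so $u_\theta$ is within $e^{-N/14}$ of a corresponding unit eigenvector. The Feynman–Hellmann formula and $g(\theta)=0$ give $|\lambda_j'(z)|\le Ce^{-N/14}$. This contradicts (5.2).

**(c)** This is the one-barrier argument of [BJL+], with a shell in place of an interval. Decrease $\varepsilon_0$ so that all the spectra lie in a fixed compact subset of the interior of $I$.

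Let $N=|n|$ be large, and put $y=e^{-N^{1-2\kappa}}$. Let $z$ lie on the boundary of the rectangle $I+i[-y,y]$. Then $\|(H_\theta-z)^{-1}\|\le1/y$. Put $\psi=(H_\theta-z)^{-1}\delta_0$.

Choose a barrier for $(\theta,\operatorname{Re}z)$ with $M_0=N/2$. Since $y\le e^{-5\ell(N)}$, (4.1) gives $|\psi(x)|\le Ce^{-w}/y$ for $|x|\in\{M,M+1\}$. Therefore
$$|\psi(n)|\le\|1_{Q_M^c}\psi\|\le y^{-1}\|(H_\theta-z)1_{Q_M^c}\psi\|\le CN^dy^{-2}e^{-w}\le e^{-w/2}.$$
Integrating $e^{-itz}\psi(n)$ around the rectangle gives
$$|\langle\delta_n,e^{-itH_\theta}\delta_0\rangle|\le Ce^{-|n|^{1-\kappa}/40}\qquad\text{if }|t|\le e^{|n|^{1-2\kappa}}.$$
Use this bound for $|n|\ge C(\log(2+|t|))^{1/(1-2\kappa)}$, and use unitarity for the remaining sites. ∎

## 7. Admissible potentials and duality

Write $\mathbf e(s)=e^{2\pi is}$.

**Proof of Proposition 2(i).** If $V=E$ on a closed geodesic, then $V=E$ on its complexification, so $V$ is not admissible at $E$.

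The converse is a special case of the Ax–Lindemann theorem, and we include a proof. Suppose that $V=E$ on a branch of an algebraic curve through a real point $a$. The coordinates $g=(g_1,\dots,g_b)$ are meromorphic functions on the compact normalization of that curve.

Exponentials $e^{f_j}$ of such functions, with pairwise nonconstant differences $f_i-f_j$, are linearly independent over the function field. Indeed, take a shortest relation $\sum a_je^{f_j}=0$, normalized so that $a_1=1$ and $f_1=0$. Differentiation and minimality give $da_j/a_j=-df_j$ for $j>1$. The left side has only simple poles, while the right side has a pole of order at least two. This is impossible.

Write $V-E=\sum c_k\mathbf e(k\cdot\theta)$. The lattice $\mathcal L=\{k\in\mathbb Z^b:k\cdot g\text{ is constant}\}$ has rank less than $b$. By linear independence,
$$\sum_{k\in k_0+\mathcal L}c_k\mathbf e(k\cdot a)=0\qquad\text{for every }k_0.$$
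Choose a nonzero integer vector $q\perp\mathcal L$. Then $V=E$ on $a+\mathbb Rq$. ∎

**Proof of Proposition 2(ii).** Admissibility on $\mathbb R$ is an open condition, by Lemma 2.3 applied to an interval containing $V(\mathbb T^b)$ in its interior. Having no extra periods means that the Fourier support generates $\mathbb Z^b$, which is an open and dense condition.

Trigonometric polynomials are dense in $\mathcal A$. Consider the real ones with Fourier support in $[-m,m]^b$, where $2m>b$. Fix $q\ne0$, and choose $i$ with $q_i\ne0$.

If $V(\theta+sq)$ is constant in $s$, its coefficients at $\mathbf e(jq_is)$ vanish for $1\le j\le m$. These equations express the $m$ complex Fourier coefficients of $V$ on the positive $i$-th axis as smooth functions of $\theta$ and the remaining coefficients. Since $2m>b$, the polynomials for which this happens at some $\theta$ form a null set. Take the countable union over $q$, and apply (i). ∎

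**Proof of Corollary 3.** Let $A$ have columns $k_i$, and let $V=2\sum_{j=1}^b\cos2\pi\theta_j$. This potential has no extra periods. On a closed geodesic where $V$ is constant, at least two coordinates move and their contributions cancel. The constant therefore has modulus at most $2b-4$. So Theorem 1(a),(b) apply on $I=\pm[2b-4+\delta,\,2b+1]$, where we may assume $\delta<1$.

We use Aubry duality in the spirit of [GJLS]. Define
$$S^n\psi(y)=\psi(y+n),\qquad M^k\psi(y)=\mathbf e(k\cdot(\theta+Ay))\psi(y),$$
$$\widetilde S^n\phi(m)=\mathbf e(n\cdot(x+A^{\mathsf T}m))\phi(m),\qquad\widetilde M^k\phi(m)=\phi(m-k).$$
Both pairs satisfy $S^nM^k=\mathbf e(k\cdot An)M^kS^n$. For both, the phase average of the $(0,0)$ entry of $M^kS^n$ vanishes unless $k=0$ and $n=0$. The operators $H_\theta$ and $\widetilde H_x$ are the same polynomial in the respective pairs. Hence
$$\int\mathbf e(-n\cdot x)\langle\delta_0,f(\widetilde H_x)\delta_0\rangle\,dx=\int\langle\delta_0,f(H_\theta)\delta_n\rangle\,d\theta\tag{7.1}$$
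for polynomials $f$, and therefore for bounded Borel $f$.

Let $f$ be supported in $I$. Let $u$ range over the real unit eigenvectors of $H_\theta$, up to sign, with eigenvalues $E_u\in I$. The right side of (7.1) is $\int\sum_uf(E_u)u(0)u(n)\,d\theta$. Insert $1=\sum_yu(-y)^2$, and use that the eigenvectors of $H_{\theta+Ay}$ are $u(\cdot+y)$. The expression becomes
$$\int\sum_uf(E_u)u(0)^2\sum_yu(y)u(y+n)\,d\theta.$$
The inner sum is the $n$-th Fourier coefficient of $|\hat u|^2$.

Let $\mu_x$ be the spectral measure of $\widetilde H_x$ at $\delta_0$. We have shown that, on $\mathbb T^d\times I$,
$$\mu_x(dE)\,dx=\int\sum_uu(0)^2\,\bigl(|\hat u(x)|^2dx\otimes\delta_{E_u}(dE)\bigr)\,d\theta.$$
The right side vanishes on every set that is null for $dx\otimes\mathcal N$. By Theorem 1(b), it is absolutely continuous with respect to $dx\,dE$.

By uniqueness of disintegration, $\mu_x$ is absolutely continuous on $I$ for almost every $x$. Translating $x$ gives the same conclusion for the spectral measure at every $\delta_m$. ∎
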